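\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{theorem}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[Proposition]{Definition}
\newtheorem{remark}[Proposition]{Remark}

\begin{document}
\title{Attractors and complexity of interval translation maps\\ along every monotone family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study piecewise translations of an interval that are not required to be injective. We prove that in \emph{every} $C^1$ one-parameter family whose translations increase with positive speed, almost every map is of finite type: after finitely many iterations it becomes an interval exchange. The itineraries of these maps have eventually affine complexity. For affine families we also obtain the equidistribution of all the orbits. In particular, the theorem of Kerckhoff, Masur and Smillie extends to billiards in rational polygons with one-sided mirrors, whose dynamics is not invertible.
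\end{abstract}

\section{Introduction}

Let $c_0<c_1<\dots<c_N$ with $N\geq2$, let $X:=[c_0,c_N)$ and $X_i:=[c_{i-1},c_i)$. A map $T:X\to X$ is an \emph{interval translation map} with pieces $X_1,\dots,X_N$ if there are real numbers $\gamma_1,\dots,\gamma_N$ such that
\[
T(x)=x+\gamma_i\qquad\forall\,x\in X_i .
\]
The images of the pieces may overlap. When they do not, $T$ is an interval exchange. The \emph{itinerary} of $x$ is the sequence $\theta$ defined by $T^n(x)\in X_{\theta_n}$, and its \emph{complexity} $p(\theta,n)$ is the number of words of length $n$ occurring in it.

These maps are the limit case $\lambda=1$ of the piecewise contractions $x\mapsto\lambda x+\gamma_i$. Catsigeras, Guiraud and Meyroneinc \cite{CGM} proved that the itineraries of a piecewise contraction with separated images have eventually affine complexity, of slope at most $N-1$. Pires \cite{P19} then showed that the non-periodic ones come from interval exchanges. Without injectivity, Nogueira, Pires and Rosales \cite{NPR} proved that for every piecewise affine map $f$ of slope $|\lambda|<1$, the map $f+t \bmod 1$ is asymptotically periodic for almost every $t$. Our purpose is to obtain the corresponding result when there is neither contraction nor injectivity. The role of asymptotic periodicity is then played by the following property.

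\begin{definition}{\bf (Finite type)}
The map $T$ is of \emph{finite type} if $T^{n+1}(X)=T^n(X)$ for some $n$, and of \emph{infinite type} otherwise.
\end{definition}

\noindent In the first case the attractor $\bigcap_nT^n(X)$ is a finite union of intervals, which $T$ exchanges. Boshernitzan and Kornfeld \cite{BK} found a map of infinite type, with a Cantor attractor, and the conjecture named after them states that such maps have zero Lebesgue measure in the space of all parameters. Results of this kind were obtained for the families of Bruin and Troubetzkoy \cite{BT} and of Bruin \cite{B07}, for double rotations \cite{SIA,BC,AFHS}, and for $N=3$ \cite{V14}. For arbitrary $N$, Drach, Staresinic and van Strien \cite{DSS1,DSS2} proved that finite type holds on an open and dense set.

A statement about almost every point of the parameter space gives no information on a prescribed curve. However, the family $T+t\bmod 1$ is a curve, and so is the family obtained by varying the direction in a given billiard table with one-sided mirrors \cite{ST1,ST2}. For the unique ergodicity of interval exchanges, this is the difference between the theorem of Masur and Veech \cite{M82,V82} and that of Kerckhoff, Masur and Smillie \cite{KMS}. We treat all the curves of the following kind.

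\begin{definition}{\bf (Monotone family)}\label{MONO}
Let $\{T_t\}$ be interval translation maps with $N$ pieces, whose parameters $c_i(t)$ and $\gamma_i(t)$ are $C^1$ functions on an open interval. The family is \emph{monotone} if, for each $t$, the sum $\gamma'_{\theta_0}(t)+\dots+\gamma'_{\theta_{n-1}}(t)$ tends to $+\infty$ with $n$, uniformly over the itineraries $\theta$ of $T_t$.
\end{definition}

\noindent The basic example is a family with $\gamma_i'>0$ for all $i$. The discontinuities may be fixed or may move in any way, and no arithmetic condition is imposed.

\begin{theorem}\label{TH}
Let $\{T_t\}$ be a monotone family with $N$ pieces. Then, for Lebesgue almost every $t$:

1) The map $T_t$ is of finite type and has no periodic point.

2) For every itinerary $\theta$ of $T_t$ there exist $\alpha\in\{1,\dots,N-1\}$ and $\beta\in\Z$ such that $p(\theta,n)=\alpha n+\beta$ for all large $n$.

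3) If the functions $c_i$ and $\gamma_i$ are affine, there are finitely many absolutely continuous probability measures such that every orbit of $T_t$ is equidistributed with respect to one of them.
\end{theorem}

A \emph{rational polygon with one-sided mirrors} is a polygon containing finitely many segments, each one reflecting on one side and transparent on the other, such that the linear parts of the reflections in the sides and in the mirrors generate a finite group.

\begin{Corollary}\label{COR}
1) For every piecewise translation $T$ of the circle, the three conclusions of Theorem \ref{TH} hold for $T+t\bmod 1$, for almost every $t$.

2) For every rational polygon with one-sided mirrors, they hold for the Poincar\'e map of the billiard flow in almost every direction.

3) Let $\mathcal P$ be a $C^1$ submanifold of the parameter space, each of whose tangent spaces contains a vector with positive components along $\gamma_1,\dots,\gamma_N$. Then almost every map of $\mathcal P$ is of finite type.
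\end{Corollary}

\noindent The Boshernitzan--Kornfeld conjecture is the particular case of part 3) in which $\mathcal P$ is the interior of the whole parameter space.

The difficulty with a single curve is that one cannot perturb the orbits of the discontinuities independently. If we renormalize near a density point of the parameters of infinite type, we obtain in the limit an arbitrary affine family, which could a priori consist only of maps of infinite type. The main step is to exclude this. We show that if no discontinuity ever leaves the attractor along an affine family, then the orbits joining two discontinuities come in pairs, like the two sides of a saddle connection on a translation surface. The proof is an induction on the number of distinct critical values, combined with a balance between gaps and overlaps.

Some ingredients have precedents. Inducing near all the discontinuities at once is in the spirit of Ferenczi and Zamboni \cite{FZ}. Lemma \ref{ND} is modelled on the non-divergence estimates of \cite{KMS,MW}. Lemmas \ref{MIN} and \ref{FT} are close to results of Schmeling and Troubetzkoy \cite{ScT}, and the matching of critical orbits in Lemma \ref{MATCH} is central in \cite{DSS1}. We prove all of these in the form we need. The theorem of \cite{KMS} is used only for part 3) of Theorem \ref{TH}.

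Section \ref{SMOD} sets up the renormalization. Section \ref{SGAP} shows how a small gap can be moved onto a discontinuity. Section \ref{SLINE} contains the induction, and Section \ref{SEND} proves Theorem \ref{TH} and Corollary \ref{COR}.

\section{Models and their renormalization}\label{SMOD}

\subsection{Preliminary results on models}

We work with maps that describe the dynamics in a neighbourhood of the discontinuities. We write $|\cdot|$ for Lebesgue measure and $U_r(S)$ for the closed $r$-neighbourhood of $S\subset\R$.

\begin{definition}{\bf (Model)}
Let $\ell>0$, let $\Delta\subset\R$ be a finite set whose points are more than $4\ell$ apart, and let $M:=U_\ell(\Delta)$. Each $c\in\Delta$ has two \emph{sides} $c^-$ and $c^+$, with \emph{pieces} $M_{c^-}:=[c-\ell,c]$ and $M_{c^+}:=[c,c+\ell]$. A \emph{model} $A$ of width $\ell$ assigns to each side $a$ a number $\gamma_a$ such that $M_a+\gamma_a$ contains a point of $\Delta$ in its interior. The \emph{critical value} of $a=c^\pm$ is $v_a:=c+\gamma_a$.
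\end{definition}

Note that $M_a+\gamma_a\subset\Int M$. We regard $A$ as a map with two values on $\Delta$. Thus an \emph{orbit} is a finite or infinite sequence of points $z_n$, together with an \emph{itinerary} of sides $a_n$, such that $z_n\in M_{a_n}$ and $z_{n+1}=z_n+\gamma_{a_n}$. A \emph{past} of $z$ is an orbit ending at $z$. Let $\Lambda_n$ be the set of the points having a past of length $n$. The \emph{attractor} $\Lambda=\Lambda(A):=\bigcap_n\Lambda_n$ is the set of the points having an infinite past, and $A$ is of \emph{finite type} if $\Lambda=\Lambda_n$ for some $n$.

The \emph{ray} $c^\pm$ is the forward orbit of $c$ which uses the side of sign $\pm$ each time it is in $\Delta$. A \emph{connection} is an orbit of positive length whose two ends, and no other point, belong to $\Delta$. Its sign is that of its first side. A model is \emph{regular} if it has no connection. A regular model has no periodic orbit, because a periodic orbit can be translated until it meets $\Delta$.

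\begin{lemma}\label{REC}
The following statements hold, as well as those obtained by exchanging left and right.

1) Suppose that an infinite orbit satisfies $[z_n,z_n+r]\subset M_{a_n}$ for some $r>0$ and all $n$. If it is a forward orbit, it is eventually periodic. If it is a past, it is periodic.

2) Let $\{z_n\}_{n\leq0}$ be a non-periodic past such that no $z_n$ with $n<0$ is the left endpoint of $M_{a_n}$. Then it accumulates from the right on some $b\in\Delta$ such that the ray $b^+$ accumulates on $z_0$ from the left.
\end{lemma}

\begin{proof}
1) If $|z_{i+p}-z_i|<r$, then $a_{i+p}=a_i$, and by induction $z_{n+p}-z_n$ is constant for $n\geq i$. Among any $\lceil |M|/r\rceil+1$ consecutive points there is such a pair. For a past, the same $p$ therefore works for arbitrarily negative $i$. In both cases the constant is zero, since $M$ is bounded.

2) Let $r_n>0$ be the distance from $z_n$ to the left endpoint of $M_{a_n}$. By 1), $\inf r_n=0$. Hence there are infinitely many $n$ such that $r_n<r_j$ for all $n<j<0$. For infinitely many of them $z_n-r_n$ is the same point $b\in\Delta$. The points $z_j-r_n$ with $n\leq j\leq0$ then lie on the ray $b^+$.
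\end{proof}

\begin{lemma}\label{MIN}
Let $A$ be regular. Every $z\in\Lambda$ belongs to a compact set $\Omega\subset\Lambda$ which meets $\Delta$, contains all the images of its points, accumulates from both sides on each point of $\Omega\cap\Delta$, and is the set of accumulation points of every infinite forward orbit it contains. Moreover, every infinite past of $z$ accumulates on $z$.
\end{lemma}

\noindent We call $\Omega$ the \emph{minimal set} of $z$. Two minimal sets are equal or disjoint.

\begin{proof}
Let $\Omega$ be the set of accumulation points of some forward orbit. Each point of $\Omega$ has an infinite past in $\Omega$, and the image of $\Omega\setminus\Delta$ is contained in $\Omega$. If $\Omega$ accumulates on $b\in\Delta$ from one side, it contains the corresponding critical value, and hence the whole ray. Lemma \ref{REC} now shows that $\Omega$ meets $\Delta$ and accumulates from both sides on each point of $\Omega\cap\Delta$. So $\Omega$ contains all the images of its points.

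If $\dist(w,\Omega)$ is small, then $w$ and a closest point of $\Omega$ lie in the same piece. Thus the distance to $\Omega$, once small, does not increase along an orbit. This applies also to the set $\Omega'\subset\Omega$ of accumulation points of an orbit in $\Omega$. Since the orbit defining $\Omega$ approaches $\Omega'$, we get $\Omega'=\Omega$. Finally, the set of accumulation points of an infinite past of $z$ contains a forward orbit, and therefore a set $\Omega$ as above. The same property of the distance gives $z\in\Omega$.
\end{proof}

\begin{lemma}\label{FT}
A regular model is of finite type if and only if $\Delta\cap\Lambda\subset\Int\Lambda$. In this case $\Lambda$ is a finite union of non-degenerate intervals.
\end{lemma}

\begin{proof}
If $\Delta\cap\Lambda\subset\Int\Lambda$, then for large $n$ the set $\Lambda_n\setminus\Lambda$ is at a positive distance from $\Delta$. By Lemma \ref{REC} and compactness, the orbits contained in it have bounded length. So $\Lambda_{n'}=\Lambda$ for some $n'$.

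Conversely, if $\Lambda=\Lambda_n$ then $\partial\Lambda$ is finite. A preimage in $\Lambda$ of a point of $\partial\Lambda$ belongs to $\partial\Lambda\cup\Delta$. As there is no periodic orbit, each point of $\partial\Lambda$ is reached at a positive time by a ray issued from $\Delta\cap\Lambda$. By regularity $\partial\Lambda\cap\Delta=\emptyset$, and it follows that no point of $\Lambda$ is isolated.
\end{proof}

\subsection{Families and induction}

A \emph{family} $\{A_t\}$ consists of models with the same $\Delta$ and $\ell$, where each $\gamma_a$ is a $C^1$ function on an open interval and $\gamma_a'>0$. It is a \emph{line} if the $\gamma_a$ are affine. The \emph{height} of a finite orbit is the sum of the $\gamma'_{a_n}(t)$ over its itinerary. Since heights are positive, all but countably many parameters of a family are regular. The \emph{rank} of a model is the number of distinct pairs (sign of $a$, $v_a$). The rank of a line is defined in the same way, the $v_a$ being considered as functions of $t$.

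To compare models of different widths we use the coordinate $(z-c)/\ell$ near each $c\in\Delta$. Convergence of models means convergence of the critical values in these coordinates. A limit of orbits is an orbit. In particular, the set $\{(t,z):z\in\Lambda(A_t)\}$ is closed.

\begin{definition}{\bf (Induced model)}
Let $0<r<\ell$ and let $\{z_n\}$ be the ray $a=c^\pm$. Its \emph{window} at time $n$ is the closed interval with endpoints $z_n$ and $z_n\pm r$. Let $n_a\geq1$ be the first time at which the window contains a point of $\Delta$ in its interior. This point is the \emph{target} of $a$, and the itinerary of the ray up to time $n_a$ is the \emph{word} of $a$. A set $S\subset\Delta$ is \emph{closed at scale} $r$ if all its sides have a target in $S$. The \emph{induced model} is then the model of width $r$ on $S$ with critical values $z_{n_a}$. Its \emph{margin} is the smallest distance to $\Delta$ of an endpoint of a window, over the sides $a$ of $S$ and the times $1,\dots,n_a$.
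\end{definition}

If the ray $a$ is not eventually periodic, then $n_a$ is finite by Lemma \ref{REC}, and $n_a\to\infty$ as $r\to0$. For a regular model the margin is positive except for countably many $r$. The set $\Delta\cap\Lambda$, and the set $\Delta\cap\Omega$ for any minimal set $\Omega$, are then closed at all small scales, because a target lies within $r$ of the ray.

\begin{remark}\label{IND}
Let $A'$ be induced by $A$ on $S$ at scale $r$, with margin $\kappa>0$. We will often use the following facts.

\noindent{\bf 1.} If $A$ is perturbed so that the windows move by less than $\kappa/2$, then $S$ remains closed, with the same words and a margin at least $\kappa/2$. So a family induces a family near the given parameter. A line induces a line whose rank is not larger.

\noindent{\bf 2.} Consider an orbit of $A$ which starts in $U_r(S)$, or at a distance less than $\kappa$ from the critical value of a side of $S$. Its itinerary is a concatenation of words of sides of $S$, the first one being deprived of its first letter in the second case. The points between consecutive words form an orbit of $A'$. All the other points are at a distance at least $\kappa$ from $\Delta$, except those of the truncated first word, which avoid $\Delta$.

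\noindent{\bf 3.} We have $\Lambda(A')\subset\Lambda(A)$. If $A$ is regular, so is $A'$, and $S\cap\Lambda(A)\subset\Lambda(A')$ by the last assertion of Lemma \ref{MIN}.
\end{remark}

\subsection{Limit lines}

In this subsection $\{A_t\}$ is a family and $t_0$ is a regular parameter. Let $L$ be such that $1/L\leq\gamma'_a\leq L$ near $t_0$. Fix $\eps_k\searrow0$ and let $I_k:=(t_0+\eps_k,t_0+2\eps_k)$. Since $A_{t_0}$ has neither connections nor periodic orbits, there is a sequence $n_k\to\infty$ with the following property for $|t-t_0|\leq3\eps_k$. At the times $1,\dots,n_k$, no ray of $A_t$ comes within $\sqrt{\eps_k}$ of $\Delta$, and no orbit comes within $\sqrt{\eps_k}$ of its starting point. We call \emph{scale} a sequence $r_k$ such that
\[
\eps_k=o(r_k),\qquad r_k=o(n_k\eps_k)\qquad\text{and}\qquad r_k=o(\sqrt{\eps_k}).
\]

\begin{lemma}\label{ND}
Let $r_k$ be a scale and $\eta>0$. There exist $\vartheta>0$ and, for large $k$, sets $G_k\subset I_k$ of regular parameters with $|G_k|\geq(1-\eta)|I_k|$, such that the following holds for all $t\in G_k$ and $j\geq0$, with $s:=2^{-j}r_k$ and $s':=\vartheta4^{-j}r_k$.

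1) If $z_n$ is the first point of a ray, with $n\geq1$, such that $\dist(z_n,\Delta)<s$, then $\dist(z_n,\Delta)>s'$.

2) If an orbit $z_0,\dots,z_p$ with $p\geq1$ stays at a distance at least $s$ from $\Delta$, then $|z_p-z_0|>s'$.
\end{lemma}

\begin{proof}
Let $\vartheta<1/16$. It is enough to show that each condition fails on a set of measure at most $C(s'/s)|I_k|$, where $C$ depends only on $L$ and $\#\Delta$, and then to sum over $j$.

1) Fix the ray, and suppose that the condition fails at $t$, at the time $n>n_k$. Let $J$ be the interval of radius $s/(4Ln)=o(\eps_k)$ centred at $t$. On $J$ the points $z_1,\dots,z_n$ move by at most $s/4$. So $z_n$ remains at a distance less than $s$ from $\Delta$, and the previous points remain at a distance at least $3s/4$. Hence the condition can fail in $J$ only at the time $n$, which happens on a set of measure at most $2Ls'/n=4L^2(s'/s)|J|$. We conclude by covering with such intervals, with multiplicity at most two.

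2) For a word $w$ of length $p$, let $d_w(t)$ be the sum of its translations. If the condition fails, then it fails for an orbit whose itinerary is not a power of a shorter word. Choose one such itinerary $w$ in each class modulo cyclic shifts that occurs, and a parameter $t_w\in I_k$ where it violates the condition. We have $p>n_k$. Let $J_w$ be the interval of radius $s/(16Lp)=o(\eps_k)$ centred at $t_w$. The parameters of $I_k$ with $|d_w|\leq s'$ have measure at most $16L^2(s'/s)|J_w|$. So it suffices to show that any $t$ belongs to at most $\#\Delta$ of the intervals $J_w$.

If $t\in J_w$, then $|d_w(t)|\leq s/8$ and the points which follow $w$ form an interval of length at least $s$. Some iterate of its left endpoint is the left endpoint of a piece, and it lies in $\Int M$, so it is a point $c\in\Delta$. The points at a distance between $s/4$ and $3s/4$ to the right of the left endpoint follow $ww$. Hence the interval $c+[s/4,3s/4]$ follows a cyclic shift $u$ of $w$. If a second word gives the same $c$ and a shift $u'$, then $c+[3s/8,5s/8]$ follows both $uu'$ and $u'u$. So $uu'=u'u$, and $u=u'$ because neither is a proper power.
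\end{proof}

\begin{lemma}\label{COMP}
Let $t_k\in G_k$. Along a subsequence, there exist $\sigma\in(1/2,1)$ and $\kappa>0$ such that the models induced by $A_{t_k}$ on $\Delta$ at scale $\sigma r_k$ have margin at least $\kappa r_k$ and converge to a regular model.
\end{lemma}

\begin{proof}
Call \emph{visit} a point of a ray, at a positive time, whose distance to $\Delta$ is less than $r_k$. By condition 1) and induction on $i$, the $i$-th visit is at a distance at least $\vartheta_ir_k$ from $\Delta$, where $\vartheta_i>0$ does not depend on $k$. Pass to a subsequence along which each of these distances, divided by $r_k$, converges. The limits are not zero, and we choose $\sigma$ different from all of them.

Before the time $n_a$, the midpoints of the windows form an orbit which stays at a distance at least $r_k/4$ from $\Delta$. By condition 2) they are $\vartheta r_k/16$ apart, and so are the points of any parallel orbit. Hence a ray makes a bounded number of visits while it follows one word. This gives the bound on the margin, and the induced models converge to a model along a subsequence. A connection of the limit would give a visit of bounded index at a distance $o(r_k)$ from $\Delta$, which is impossible.
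\end{proof}

We shall use the following consequence of the Hardy--Littlewood maximal inequality.

\medskip
\noindent{\bf (HL)} If the sets $Z_k\subset I_k$ have relative measure tending to $0$, then outside a subset of $I_k$ of relative measure tending to $0$, the density of $Z_k$ in all the intervals containing the point tends uniformly to $0$.

\begin{Proposition}\label{ZOOM}
Let $F\subset\Delta$, let $C>0$, and let $E$ be a measurable set of parameters with right density $1$ at $t_0$. Suppose that for every $t\in E$, each $c\in F$ has a past under $A_t$ which is infinite or starts within $C(t-t_0)$ of a critical value. Then there exist $t_k\searrow t_0$, $\ell_k\to0$, and disjoint subsets of $\Delta$ covering $F$, such that for each of these subsets $S$ there are numbers $y_k>0$ with the following properties.

1) We have $y_k=o(t_k-t_0)$ and $t_k-t_0=o(\ell_k)$.

2) For $|x|<1$, the set $S$ is closed for $A_{t_k+y_kx}$ at scale $\ell_k$, with margin at least a constant times $\ell_k$. The induced families $\{B^k_x\}$ converge in the $C^1$ topology to a line $\{B_x\}$.

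3) There are measurable sets $\mathcal G_k\subset(-1,1)$ with $|\mathcal G_k|\to2$ such that, for $x\in\mathcal G_k$, the parameter $t=t_k+y_kx$ is regular and belongs to $E$, and no orbit starting within $C(t-t_0)$ of $v_{b^+}$ with $b\in F\setminus S$ reaches $S$.

4) We have $S\cap F\subset\Lambda(B_x)$ for all $x$.

5) Let $a$ be a side of $S$, and let $a'$ be a side of the same sign of one of the subsets. If $v_a(t_0)=v_{a'}(t_0)$, then $a'$ is a side of $S$ and has the same critical value as $a$ in every $B_x$. In particular, the rank of $\{B_x\}$ is at most that of $A_{t_0}$.
\end{Proposition}

\begin{proof}
Fix a scale $r_k$, a number $\eta$ and any sequence $t_k\in G_k\cap E$. Let $B'$ be the regular limit given by Lemma \ref{COMP}. We claim that $F\subset\Lambda(B')$. By Remark \ref{IND}, each $c\in F$ has a past under the $k$-th induced model which is infinite or starts within $o(r_k)$ of a critical value. In the second case its length tends to infinity, since $B'$ has no connection. The claim follows by taking limits.

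Let $\Omega$ be the minimal set of $c\in F$ for $B'$, let $S:=\Delta\cap\Omega$, and let $\mathcal E$ be the set of the sides whose piece meets $\Omega\setminus\Delta$. By Lemma \ref{MIN}, for a suitable small $\rho$, the set $S$ is closed for $B'$ at scale $\rho$ with positive margin, and each of its words uses all the sides of $\mathcal E$ and no other. We take the same $\rho$ for all $c\in F$ and put $\ell_k:=\rho\sigma r_k$. By Remark \ref{IND}, for large $k$ the set $S$ is closed for $A_{t_k}$ at scale $\ell_k$, with margin at least a constant times $\ell_k$. Each of its words is a concatenation of a bounded number of words of scale $\sigma r_k$, in which those of the sides of $\mathcal E$ all occur, and only those. Since $c^+\in\mathcal E$, the following property holds for all $t$ in a neighbourhood of $t_k$:

\medskip
\noindent$(R_{r_k})$ For $c\in F$, every infinite forward orbit starting within $C(t-t_0)$ of $v_{c^+}$ comes infinitely often within $r_k$ of $c$.

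\medskip
\noindent As $\eta$ and $t_k\in G_k\cap E$ were arbitrary, $(R_{r_k})$ holds on an open subset of $I_k$ whose relative measure tends to $1$. This is true for every scale.

Now take two scales with $r'_k=o(r_k)$. Let $E_k\subset I_k$ be the set of the regular parameters of $E$ in the open set where $(R_{r'_k})$ holds. By (HL) we can choose $t_k\in G_k\cap E$, for the scale $r_k$ and $\eta=1/4$, in the middle half of $I_k$ and such that the density of $E_k$ in the subintervals of $I_k$ containing $t_k$ tends uniformly to $1$. Perform the construction above with this sequence.

Given $S$, let $H_k$ be the largest height at $t_k$ of the words of scale $\sigma r_k$ of the sides in $\mathcal E$. Then $H_k\geq n_k/L$, and the heights of the words of $S$ at scale $\ell_k$ lie between $H_k$ and a constant times $H_k$. Let $y_k:=\kappa'\ell_k/H_k$, where $\kappa'>0$ is a small constant. Then 1) holds. By continuity of the $\gamma'_a$, heights vary on $I_k$ by factors tending uniformly to $1$. Together with Remark \ref{IND}, this gives 2) along a subsequence.

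Let $\mathcal G_k:=\{x\in(-1,1):t_k+y_kx\in E_k\}$. An orbit which reaches $S$ never comes afterwards within $r'_k$ of $\Delta\setminus S$, so 3) follows from $(R_{r'_k})$. For $x\in\mathcal G_k$ and $c\in S\cap F$, the same property gives arbitrarily long orbits of $B^k_x$ ending within $r'_k=o(\ell_k)$ of $c$. Every $x$ is a limit of points of $\mathcal G_k$, which proves 4). In 5), the two critical values differ by $O(\eps_k)=o(\ell_k)$ on $I_k$. So the two rays remain parallel until they reach the same target.
\end{proof}

\section{Gaps near a model of finite type}\label{SGAP}

\subsection{Matching of the rays}

Let $B$ be a regular model of finite type, with attractor $\Lambda$, and let $F:=\Delta\cap\Lambda$. We call \emph{blocks} the closures of the components of $\Lambda\setminus\Delta$.

\begin{lemma}\label{MATCH}
The images of the blocks cover $\Lambda$ and have disjoint interiors. There is a permutation $c\mapsto c'$ of $F$ such that the rays $c^+$ and $c'^-$ have the same first point $p_c\in\Int\Lambda$ at positive times. The points which precede $p_c$ on these rays, for $c\in F$, are the endpoints of the blocks. The points $p_c$ are the only ones which belong to the images of two blocks.
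\end{lemma}

\begin{proof}
The images cover $\Lambda$ and their total length is $|\Lambda|$, which proves the first assertion. Call \emph{junction} a point where two images meet. The left endpoints of the blocks are the points of $F$ and the left endpoints of the components of $\Lambda$. They are sent bijectively onto the set formed by the junctions and the left endpoints of the components. As there is no periodic orbit, they form disjoint chains leading from the points of $F$ to the junctions. The same holds for the right endpoints.
\end{proof}

In particular, distinct points $c\in F$ have distinct critical values $v_{c^+}$. Also, a past of $p_c$ in $\Lambda$ follows one of the two rays backwards.

For a model close to $B$, continue these finite parts of rays with the same itineraries. Let $p_c^+$ and $p_c^-$ be the continuations of $p_c$ along $c^+$ and $c'^-$, and let
\[
\delta_c:=p_c^+-p_c^- .
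\]
The continued endpoints define perturbed blocks, whose union we denote by $Y$. The two endpoints of a block undergo the same translation. Summing over the blocks gives $\sum_c(p_c^+-c)=\sum_c(p_c^--c')$, that is,
\begin{equation}\label{SUM}
\sum_{c\in F}\delta_c=0 .
\end{equation}
If all the $\delta_c$ vanish, the images of the perturbed blocks tile $Y$. Then $Y$ is contained in the perturbed attractor, and $F\subset\Int Y$.

\subsection{Moving a gap onto a discontinuity}

Along a line, the difference between the ends of two finite itineraries issued from $\Delta$ is an affine function. A parameter is \emph{generic} if it is not an isolated zero of any of these countably many functions. Generic parameters are regular.

Let $\{B^k_x\}$, with $|x|<1$, be families of width $1$ converging in the $C^1$ topology to a line $\{B_x\}$. Let $x_*$ be a generic parameter at which this line is of finite type. We use the notation above for $B=B_{x_*}$. For each $c\in F$ fix a number $K_c\geq0$ and a finite union of compact intervals $Q_c\subset\R$. Let $\eps=\eps_k(x)\geq0$ be given functions.

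\begin{definition}
A past under $B^k_x$ is \emph{admissible} if it uses each side $c^-$ with $c\in F$ only at points $z\leq c-\eps K_c$, and if it is infinite or starts in $v_{c^+}+\eps Q_c$ for some $c\in F$. We denote by $W^k_x$ the set of the points having an admissible past.
\end{definition}

Thus a small interval is removed on the left of each discontinuity, and small intervals are supplied near its right critical value. The next proposition says that if the discontinuities keep an admissible past, then the supply must compensate the loss.

\begin{Proposition}\label{GAP}
Let $\mathcal G_k\subset(-1,1)$ be measurable sets with $|\mathcal G_k|\to2$, such that $F\subset W^k_x$ for all $x\in\mathcal G_k$.

1) If $\eps_k>0$, $\sup\eps_k\to0$ and $\sup\eps_k/\inf\eps_k\to1$, then
\[
\sum_{c\in F}K_c\leq\sum_{c\in F}|Q_c\cap(-\infty,0)|.
\]

2) If $\eps_k=0$ and all the $Q_c$ are empty, then $F\subset\Int\Lambda(B^k_x)$ for some $k$ and some $x\in\mathcal G_k$.
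\end{Proposition}

\begin{proof}
Suppose that the conclusion fails. By (HL), choose $x_k\in\mathcal G_k$ tending to $x_*$, such that the density of $\mathcal G_k$ in the intervals containing $x_k$ tends uniformly to $1$. We will contradict this property. Below, $k$ is large and the constants do not depend on $k$.

\medskip
\noindent{\bf Step 1. The size of the defects.} At $x_k$, let
\[
g_c:=\delta_c+\eps K_{c'}-\eps|Q_c\cap(-\infty,0)|\qquad\text{and}\qquad g:=\max_{c\in F}g_c .
\]
By \eqref{SUM}, in case 1) the sum of the $g_c$ is a positive constant times $\eps$. In case 2) it is zero, but the $g_c=\delta_c$ do not all vanish. In both cases $g>0$, $g\to0$, $\eps=O(g)$ and $\delta_c=O(g)$ for all $c$.

Since $x_*$ is generic, the functions $\delta_c$ vanish identically for the limit line, so their derivatives tend to $0$. Therefore, when $|x-x_k|=O(g)$, the numbers $\delta_c$ and $\eps$ differ by $o(g)$ from their values at $x_k$. We only consider such parameters.

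\medskip
\noindent{\bf Step 2. Where orbits can merge.} Let $b\in F$ satisfy $g_b=g$. A \emph{test orbit} is a forward orbit starting within $O(g)$ of $p^+_b$. If an admissible past starts at $v_{c^+}+\eps q$, we add to it a fictitious first step, from the point $c+\eps q$ with the side $c^+$. All the points of test orbits and of admissible pasts lie within $o(1)$ of $\Lambda$. Indeed, $\Lambda=\Lambda_n$ for some $n$, and such a point either has a past of length $n$ or is at most $n$ steps after a point close to $\Lambda$. Taking limits of orbits and using Lemma \ref{MATCH}, we obtain two facts.

(a) Let $z$ be within $o(1)$ of $p_c$, and suppose that it ends an admissible past or a test orbit of positive length. According to the last side used, either this orbit left a point $c+\alpha$ along the itinerary of $c^+$ and $z=p_c^++\alpha$, or it left a point $c'-\beta$ along the itinerary of $c'^-$ and $z=p_c^--\beta$. Here $\alpha\in[0,\infty)\cup\eps Q_c$ and $\beta\geq0$, with $\beta\geq\eps K_{c'}$ for an admissible past. (A test orbit cannot start in the middle of these itineraries, because $p_b$ is not an endpoint of a block.)

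(b) If two orbits of these kinds reach the same point with different last sides, then this point is within $o(1)$ of some $p_c$, and both alternatives of (a) occur. Hence $\alpha+\beta=-\delta_c$, which forces $|\alpha|,\beta=O(g)$.

Fix a constant $C_1$ such that $C_1g$ is larger than these bounds on $|\alpha|$ and $\beta$, than $\eps|q|$ for $q\in Q_c$, and than $2|\delta_b|+\eps K_{b'}$. By (b), a test orbit which stays at a distance larger than $C_1g$ from $\Delta$ cannot be joined by an admissible past or by another test orbit, except at its starting point.

\medskip
\noindent{\bf Step 3. The gap.} By (a), the set
\[
(p_b^--\eps K_{b'},\,p_b^+)\setminus(p_b^++\eps Q_b)
\]
does not meet $W^k_x$. At $x_k$ it has measure at least $g$ and a bounded number of components. By Step 1 there are $\alpha_0\geq 0$ and $\rho\leq g/2$, with $\rho/g$ a positive constant, such that it contains the open interval $\Gamma(x)$ of radius $\rho$ centred at $z_0(x):=p_b^+(x)-\alpha_0$, for all the parameters under consideration. By Step 2:

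\medskip
\noindent$(*)$ If an orbit starts in $\Gamma(x)$ and stays at a distance larger than $C_1g$ from $\Delta$ before the time $n$, then its point at time $n$ is not in $W^k_x$.

\medskip
\noindent{\bf Step 4. An isolated approach to $\Delta$.} Let $\{z_i\}$ be a forward orbit of $z_0(x_k)$ at the parameter $x_k$, and let $d_i:=\dist(z_i,\Delta)$. Put
\[
m:=2\#\Delta+1,\qquad R:=(C_1+1)g\qquad\text{and}\qquad D:=2mR .
\]
We first claim that if $d_l>D$ for all $l\leq j$, then $|z_j-z_i|>D/2$ for all $i<j$. Otherwise, let $s:=z_j-z_i$. The points $z_l+s$ with $0\leq l\leq i$ form a test orbit ending at $z_j$. By Step 2 it is a part of the orbit $\{z_l\}$, so $z_{j-i}=z_0+s$. By (a), some $z_l$ with $l<j-i$ lies within $|s|+\alpha_0+|\delta_b|\leq D$ of $\Delta$, a contradiction.

In particular, there is a first time at which $d_i\leq D$. We deduce that there exists $n$ such that
\begin{equation}\label{DROP}
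d_n\leq3D/2\qquad\text{and}\qquad d_i>d_n+R\quad\forall\,i<n .
\end{equation}
Indeed, $d_0>3D/2$. If there were no such $n$, the running minimum of $d_i$ would take a value in each of the $m$ intervals $(D+(l-1)R,D+lR]$, $1\leq l\leq m$. Two of the corresponding points would lie on the same side of the same point of $\Delta$, contradicting the claim.

\medskip
\noindent{\bf Step 5. Conclusion.} Let $c$ be the point of $\Delta$ closest to $z_n$. It belongs to $F$, because $z_n$ is close to $\Lambda$. Continue $z_0,\dots,z_n$ as functions of $x$ with the same itinerary. They are increasing, and $z_n$ moves faster than the others. Its derivative is bounded below by a positive constant and varies by a bounded factor. Let
\[
J:=\{x:|z_n(x)-z_n(x_k)|\leq d_n+\rho\}.
\]
This interval contains $x_k$ and has length $O(g)$. For $x\in J$, by \eqref{DROP}, the orbits starting in $\Gamma(x)$ stay at a distance larger than $R-2\rho\geq C_1g$ from $\Delta$ before the time $n$. If moreover $|z_n(x)-c|<\rho$, one of them reaches $c$ at time $n$, and $(*)$ gives $c\notin W^k_x$. These parameters are not in $\mathcal G_k$, and they fill a proportion of $J$ which is bounded below, since $d_n=O(\rho)$. This contradicts the choice of $x_k$.
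\end{proof}

\section{Existence of parameters of finite type on every line}\label{SLINE}

Proposition \ref{GAP} can only be applied when the limit line has a parameter of finite type. The purpose of this section is to prove that it always has one.

\begin{theorem}\label{LINE}
Every line has uncountably many parameters of finite type.
\end{theorem}

The proof goes by induction on the rank $e$. There is no line of rank less than $2$, so we may assume throughout the section that the theorem holds for the ranks less than $e$. Under this assumption we will prove the following statement.

\begin{Proposition}\label{PAIR}
Let $\{A_t\}$ be a line of rank at most $e$ such that $\Delta\subset\Lambda(A_t)$ for all $t$. If $A_{t_0}$ has a positive connection of height $h$ ending at $c$, then it has a negative connection of height $h$ ending at $c$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{LINE} as a corollary of Proposition \ref{PAIR}]
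Given a line of rank $e$, choose a regular parameter at which $S:=\Delta\cap\Lambda$ has the smallest cardinality. For nearby parameters $\Delta\cap\Lambda\subset S$, with equality for the regular ones. We induce on $S$ at a small scale. By Remark \ref{IND} and Lemma \ref{FT}, it is enough to treat the induced line. So we may assume that $\Delta\subset\Lambda(A_t)$ for a dense set of $t$, and hence for all $t$.

Let $b\in\Delta$. Any interval of parameters contains a $t_0$ at which the ray $b^+$ returns to $\Delta$. Otherwise its itinerary would be constant on that interval and its points would move with unbounded speed. By Proposition \ref{PAIR}, for $t$ near $t_0$ the ray $b^+$ and a negative ray pass through the same point $c+(t-t_0)h$. Treating the points of $\Delta$ one after the other, we obtain an interval on which every positive ray meets a negative ray.

Let $t$ be a regular parameter of this interval, and let $z\in\Lambda$ be a point on which $\Lambda$ does not accumulate from the left. All the rays lie in $\Lambda$, so Lemma \ref{REC} shows that $z$ lies on a positive ray. On the other hand, by Lemma \ref{MIN}, $\Lambda$ accumulates from the left on every point of a negative ray. So $z$ is one of the finitely many points which precede the meetings. Hence $\Lambda$ is a finite union of intervals. By Lemma \ref{MIN} again $\Delta\subset\Int\Lambda$, and $A_t$ is of finite type.
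\end{proof}

The route of the proof of Proposition \ref{PAIR} is the following. We bypass the connections of $A_{t_0}$ and obtain a regular model of smaller rank. For $t=t_0+\eps$, the true dynamics differs from the simplified one by thin intervals, of length proportional to $\eps$, which cross the ends of the negative connections. The induction hypothesis and Proposition \ref{GAP} show that these intervals cannot overlap, and this determines the heights.

Note that the change $(z,t)\mapsto(-z,-t)$ preserves the hypotheses and exchanges the two signs. We refer to it as the \emph{symmetry}. Unless otherwise stated, rays and connections are those of $A_{t_0}$.

\subsection{The line without connections}

Let $F^\pm$ be the set of the points of $\Delta$ at which no connection of sign $\pm$ ends, and let $P^\pm$ be the set of those at which none starts. Since at most one connection of each sign starts at a point,
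\begin{equation}\label{COUNT}
\#P^\pm\leq\#F^\pm ,
\end{equation}
with equality if and only if no two connections of that sign end at the same point. Let $V$ be the set of the points of $\Delta$ having an infinite past which avoids $\Delta$ before its end.

\begin{lemma}\label{PER}
Every eventually periodic ray is periodic. The rays of the points of $V$ are not periodic, and $F^-\cup F^+\subset V$.
\end{lemma}

\begin{proof}
Take infinite pasts of $c\in\Delta$ for parameters $t\searrow t_0$. Along a subsequence their itineraries converge, and their points increase strictly to those of a past under $A_{t_0}$. No point of this past, before its end, is the left endpoint of the piece used. If $c\in F^-$, it therefore avoids $\Delta$, and $c\in V$.

Suppose that the ray $c^-$ is eventually periodic. Then all the points slightly to the left of $c$ have finite orbits, and no ray accumulates on $c$ from the left. By Lemma \ref{REC}, every infinite past of $c$ without left endpoints is periodic, and so passes through $c$. Hence the ray $c^-$ is periodic and $c\notin V$. The remaining assertions follow by symmetry.
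\end{proof}

A periodic positive ray is a cycle of positive connections. Translating it to the right until it meets $\Delta$ again, we obtain a cycle of negative connections with the same height. We call \emph{cylinder} this set of parallel periodic orbits, and \emph{width} the length of the translation. Each cycle, of either sign, bounds exactly one cylinder.

A non-periodic ray has a last point in $\Delta$, which belongs to $P^+$ or $P^-$ according to its sign. Fix a small $r$, less than half the width of each cylinder, such that for each non-periodic ray $a$ the following holds at scale $r$: the time $n_a$ comes after its last point in $\Delta$, the endpoints $z_n\pm r$ of its windows avoid $\Delta$, and its target belongs to $V$. The last condition holds for small $r$, because the target has a past of length $n_a$ which avoids $\Delta$ before its end.

Suppose that some ray is not periodic. Then $V\neq\emptyset$, and there are non-periodic rays of both signs. For $t$ near $t_0$ we define a line $\{\widetilde A_t\}$ of width $r$ on $\Delta$. If the ray $a$ is not periodic, the translation of $a$ is the sum of those of $A_t$ along the word of $a$. If it is periodic, we give to $a$ the critical value of some non-periodic side of the same sign. We denote the critical values by $\widetilde v_a(t)$.

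The model $\widetilde A_{t_0}$ is regular. Moreover, for a non-periodic ray $a$, the value $\widetilde v_a(t_0)$ depends only on the sign of $a$ and on the critical value of the last side at which this ray is in $\Delta$. The critical values of the sides which start a connection do not occur in this way, and there is at least one of them. Therefore
\begin{equation}\label{RANK}
\text{the rank of $\widetilde A_{t_0}$ is less than $e$.}
\end{equation}

From now on $F:=F^-$. For $b\notin F$, let $k_b$ be the largest height of a negative connection ending at $b$. If the ray $b^-$ is not periodic, let $K_b$ be its height up to its last point in $\Delta$. If all the rays are periodic, then $F$ is empty and the statements below about $\widetilde A$ are void.

\begin{lemma}\label{PAST}
Let $t=t_0+\eps$ be regular for $\{A_t\}$, with $\eps>0$ small, and let $c\in\Delta$.

1) If $c\in F$, it has a past under $\widetilde A_t$ which uses only non-periodic sides, and uses each side $b^-$ only at points $z\leq b-\eps K_b$. This past is infinite, or starts in $\widetilde v_{b^+}(t)+[0,\eps k_b]$ for some $b\notin F$ whose positive ray is not periodic.

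2) If the ray $c^-$ bounds a cylinder, then $c$ has a past under $A_t$ which follows the itinerary of this cylinder and starts in $b+[0,\eps k_b]$, where $b$ belongs to the positive cycle bounding it.
\end{lemma}

\begin{proof}
Say that an orbit of $A_t$ makes a \emph{crossing} at $b$ when it follows the itinerary of a negative connection ending at $b$ and arrives to the right of $b$. It then arrives in $b+[0,\eps k_b]$. Consider an orbit which is in $U_r(\Delta)$ on the side $a$ and which avoids $\Delta$. For small $\eps$ there are two possibilities.

(i) The ray $a$ is not periodic. Then, unless it makes a crossing, the orbit follows the word of $a$ and arrives in $U_r(V)$. Indeed, the windows touch $\Delta$ before the time $n_a$ only at the ends of connections, and increasing $t$ moves the orbit to the right. If $a=b^-$ and there is no crossing, the orbit started at a point $z\leq b-\eps K_b$.

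(ii) The ray $a$ is periodic. Then the orbit follows the itinerary of the cylinder and drifts to the right, until it makes a crossing at a point of the negative cycle. For fixed $\eps$ this takes a bounded time.

Take an infinite past of $c$ under $A_t$. It avoids $\Delta$ before its end, and it visits $U_r(\Delta)$ at arbitrarily negative times by Lemma \ref{REC}. Follow it from its last crossing or, if there is none, from any of these visits. By Lemma \ref{PER}, from then on it is always in case (i) or always in case (ii). In case (i) it can reach $\Delta$ only at the end of a word, at a point of $V$, or at the end of a connection of a non-periodic negative ray. In case (ii) it can reach $\Delta$ only at a point of the negative cycle. So if $c\in F$, we are in case (i) and $c$ ends a word, which gives 1). If the ray $c^-$ is periodic, we are in case (ii). As its duration is bounded, there is a last crossing, which gives 2).
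\end{proof}

\subsection{Pairing of the connections}

By Lemma \ref{PAST}, we can apply Proposition \ref{ZOOM} to the line $\{\widetilde A_t\}$ and the set $F$. We take for $E$ the set of the parameters slightly larger than $t_0$ which are regular for $\{A_t\}$, and for $C$ twice the sum of the heights of all the connections. By \eqref{RANK} and the induction hypothesis, the limit line $\{B_x\}$ of each of the resulting sets $S$ has a generic parameter $x_*$ of finite type.

\begin{lemma}\label{CHAIN}
No two connections of the same sign end at the same point. Each maximal chain of positive connections which is not a cycle (it may be reduced to a point) contains exactly one point of $F$. For each $S$ we have $S\cap\Lambda(B_{x_*})=S\cap F$.
\end{lemma}

\begin{proof}
Send each $c\in F$ to the last point in $\Delta$ of the ray $c^+$. This is a map from $F$ to $P^+$. If two points have the same image, their positive critical values in $\widetilde A_{t_0}$ coincide. By parts 4) and 5) of Proposition \ref{ZOOM}, they lie in the same $S$, belong to $\Lambda(B_{x_*})$, and have the same positive critical value in $B_{x_*}$. By Lemma \ref{MATCH} they are equal. So $\#F^-\leq\#P^+$. Using the symmetry and \eqref{COUNT}, we obtain
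\[
\#F^-\leq\#P^+\leq\#F^+\leq\#P^-\leq\#F^- .
\]
All these numbers are therefore equal, which proves the first two assertions. It follows that for any $b\in S$ there is $c\in F$ with $\widetilde v_{b^+}(t_0)=\widetilde v_{c^+}(t_0)$. If $b\in\Lambda(B_{x_*})$, the argument above gives $b=c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PAIR}]
We compare the intervals lost and supplied by the crossings, first along the chains and then in the cylinders.

For $b$ in the positive chain of $c\in F$, let $\tau(b)$ be the height from $b$ to the end of the chain, minus the height from $c$ to the end of the chain. Then $\widetilde v_{b^+}(t)=\widetilde v_{c^+}(t)+(t-t_0)\tau(b)$. Define
\[
Q_c:=\bigcup_{b\neq c}\,[\tau(b),\tau(b)+k_b],
\]
where $b$ runs over the chain. The finite pasts of part 1) of Lemma \ref{PAST} start in $\widetilde v_{c^+}(t)+(t-t_0)Q_c$ for some $c\in F$.

Fix $S$, let $x\in\mathcal G_k$ and $t=t_k+y_kx$, and consider the past of a point of $S\cap F$ given by that lemma. If it is finite, the point $c$ near whose critical value it starts belongs to $S$, by part 3) of Proposition \ref{ZOOM}. If it is infinite, it visits $U_{\ell_k}(S)$ at arbitrarily negative times, by Lemma \ref{MIN}. In both cases Remark \ref{IND} turns it into an admissible past under $B^k_x$, with $\eps_k(x):=(t-t_0)/\ell_k$. By part 1) of Proposition \ref{ZOOM} and Lemma \ref{CHAIN}, we can apply part 1) of Proposition \ref{GAP}. Summing over the sets $S$, we get
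\begin{equation}\label{BAL1}
\sum_{c\in F}K_c\leq\sum_{c\in F}|Q_c\cap(-\infty,0)| .
\end{equation}

Now let $Z$ be a cylinder of width $w$ and height $H_Z$, and fix a point $c\in\Delta$ of its negative cycle. For $b\in\Delta$ in its positive cycle, let $\tau(b)\in\R/H_Z\Z$ be the height along the cylinder from the time of $b$ to the time of $c$. Note that $b\notin F$ by Lemma \ref{PER}. Let $Q_Z\subset\R/H_Z\Z$ be the union of the arcs $[\tau(b),\tau(b)+k_b]$. Under $A_{t_0+\eps}$, an orbit in $Z$ drifts by $\eps$ times its height. So part 2) of Lemma \ref{PAST} says that $w/\eps\in Q_Z$ modulo $H_Z$, for all small $\eps$ outside a countable set. Hence
\begin{equation}\label{BAL2}
H_Z=|Q_Z| .
\end{equation}

By Lemma \ref{CHAIN}, the negative connections form disjoint cycles and chains issued from the points of $F$. From \eqref{BAL1} and \eqref{BAL2} we deduce that
\[
\sum_{b\notin F}k_b=\sum_{c\in F}K_c+\sum_ZH_Z\leq\sum_{c\in F}|Q_c\cap(-\infty,0)|+\sum_Z|Q_Z|\leq\sum_{b\notin F}k_b .
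\]
So equality holds. The intervals forming $Q_c$ lie in $(-\infty,0]$ and do not overlap. The arcs forming $Q_Z$ overlap neither each other nor themselves.

Consider a positive connection of height $h$ from $b$ to $b_1$, so that $\tau(b)=\tau(b_1)+h$. If $b_1$ were in $F$, the interval of $b$ would start at $h>0$, which is excluded. So a negative connection, of height $k_{b_1}$, ends at $b_1$. Now $\tau(b)$ is the left endpoint of the interval or arc of $b$ if $b\notin F$, and is $0$ if $b\in F$. In both cases the interval or arc of $b_1$ cannot extend beyond it, so $k_{b_1}\leq h$. By symmetry, the unique positive connection ending at $b_1$ has height at most $k_{b_1}$. Thus $k_{b_1}=h$.
\end{proof}

\section{Proof of the main results}\label{SEND}

\subsection{Finite type}

\begin{theorem}\label{MODELS}
In every family of models, almost every parameter is of finite type.
\end{theorem}

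\begin{proof}
Suppose not. By Lemma \ref{FT}, there exist $S_0\subset\Delta$ and $c\in S_0$ such that the set $E$ of the regular parameters with $\Delta\cap\Lambda(A_t)=S_0$ and $c\notin\Int\Lambda(A_t)$ has positive measure. Let $t_0\in E$ be a density point. Inducing on $S_0$ near $t_0$ and using Remark \ref{IND}, we may assume that $S_0=\Delta$.

Apply Proposition \ref{ZOOM} with $F=\Delta$, and let $S$ be the subset containing $c$. By Theorem \ref{LINE}, its limit line has a generic parameter $x_*$ of finite type, and $S\subset\Lambda(B_{x_*})$. For $x\in\mathcal G_k$, Remark \ref{IND} gives $S\subset\Lambda(B^k_x)$ and $c\notin\Int\Lambda(B^k_x)$. This contradicts part 2) of Proposition \ref{GAP}.
\end{proof}

\begin{proof}[Proof of part 1) of Theorem \ref{TH}]
If $T_t$ has a periodic orbit, the sum of the translations along it vanishes at $t$ and has a positive derivative there. So only countably many parameters have periodic points. Let $t$ be any other parameter, let $\Delta:=\{c_1,\dots,c_{N-1}\}$, and let $r>0$ be rational and small.

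Iterate each interval $[c-r,c)$ and $[c,c+r)$, with $c\in\Delta$, until it first contains a point of $\Delta$ in its interior. This happens by the argument of Lemma \ref{REC}. We obtain a self-map $R$ of $U:=\bigcup_c[c-r,c+r)$, which is a model up to the convention at the endpoints. The numbers of iterations tend to infinity as $r\to0$. So by monotonicity, for small $r$, the position of each critical value relative to its target has a positive derivative at $t$. In coordinates centred at the points of $\Delta$, the same $r$, itineraries and targets define a family of models on each interval where these derivatives are positive and the targets remain interior. There are countably many such families. By Theorem \ref{MODELS}, $R$ is of finite type for almost every $t$. The convention at the endpoints is irrelevant, since the half-open sets $R^n(U)$ stabilize as soon as their measures do.

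Let $Y=R^n(U)$ satisfy $R(Y)=Y$, and let $Y':=\bigcup_{i\geq0}T_t^i(Y)$. Then $T_t(Y')=Y'$. Every orbit enters $U$ within a bounded time. Indeed, as long as it avoids $U$, two of its points at a distance less than $r$ have the same itinerary, and their difference is repeated periodically. Such a pair occurs within a bounded time, and its difference belongs to a finite set which does not contain $0$. So every orbit enters $Y'$ within a bounded time, and $T_t^{n}(X)=Y'$ for all large $n$.
\end{proof}

\subsection{Complexity and equidistribution}

\begin{proof}[Proof of part 2) of Theorem \ref{TH}]
On its attractor, $T_t$ is an interval exchange without periodic points. Such a map decomposes into finitely many minimal components, each one a finite union of intervals \cite[\S14.5]{KH}. Suppose first that the orbit lies in a component $Z$. We count words by means of atoms, as in \cite{CGM}. The atom of a word of length $n$ is the image by $T_t^n$ of the set of the points of $Z$ which follow this word. The atoms of generation $n$ partition $Z$ and refine those of generation $n-1$. Their diameters tend to $0$, because there is no periodic point. So for large $n$ they are intervals, a word has at most two extensions, and it has two if and only if its atom contains some $c_i$ in its interior. The number of these $c_i$ does not increase with $n$. Hence $p(\theta,n+1)-p(\theta,n)$ is eventually equal to a constant $\alpha\leq N-1$, and $\alpha\geq1$ since $\theta$ is not eventually periodic. Any other itinerary is obtained by adding a finite prefix, which changes the complexity by an eventually constant amount.
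\end{proof}

\begin{proof}[Proof of part 3) of Theorem \ref{TH}]
The families of models found in the proof of part 1) are now lines. Every orbit of $T_t$ is eventually a concatenation of the finitely many itineraries defining $R$, so it suffices to prove the statement for a line $\{A_t\}$. Almost every parameter $t_1$ is generic and of finite type. For $t$ near $t_1$ the numbers $\delta_c$ vanish, and $A_t$ exchanges the perturbed blocks, whose union is $Y_t$. If $t$ is regular, every orbit enters $Y_t$, because it accumulates on $\Delta\cap\Lambda(A_t)\subset\Int Y_t$.

Above each block $J\subset M_a$ of $A_{t_1}$ place a rectangle of height $\gamma'_a$, and glue its top to the image of $J$. The left sides of the rectangles met by the ray $c^+$ before $p_c$ form a vertical segment. So do the right sides of those met by the ray $c'^-$. These two segments have the same length, because $\delta_c$ vanishes identically, and we glue them. We obtain a finite union of closed translation surfaces. For $t$ near $t_1$, the segments of the same heights issued from the points $c$ in the direction $(t-t_1,1)$ cut it into parallelograms whose bases are the blocks of $Y_t$. The return map to these bases of the flow in that direction is $A_t|_{Y_t}$.

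By \cite{KMS}, on a closed connected translation surface the flow in almost every direction is uniquely ergodic, and its infinite trajectories are equidistributed with respect to the area. This proves the statement for almost every $t$ near $t_1$. Countably many such neighbourhoods cover almost all the parameters.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
1) Cut the circle at $0$. On each of finitely many intervals of parameters, $T+t\bmod1$ is an affine family with $\gamma_i'=1$.

2) Triangulate the polygon so that the mirrors are unions of edges, and take a copy of each triangle for each element of the finite group. The trajectories then have a fixed direction, say $(t,1)$. On leaving a copy through an edge, they enter a copy which is attached along this edge by a translation. In each copy, label a trajectory by the value of $x-ty$, and place the resulting intervals of labels side by side. The Poincar\'e map, which records the passage from one triangle to the next, is an interval translation map. It depends affinely on $t$ between the directions of the edges. The derivative of the sum of the translations along an itinerary is the vertical distance travelled, up to a bounded term. This distance tends uniformly to infinity, since a straight line passing near a vertex crosses a bounded number of the triangles around it. So the family is monotone.

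3) Locally, $\mathcal P$ has $C^1$ coordinates whose first coordinate curves are monotone families. The result follows from Fubini's theorem.
\end{proof}

\begin{remark}
``Almost every'' cannot be replaced by ``every'' in Theorem \ref{TH}, since any map of infinite type belongs to a family $T+t\bmod1$. Some hypothesis on the family is also necessary: one may add to a map of infinite type a piece to which no orbit returns, and move only its image. The proof gives no bound on the Hausdorff dimension of the exceptional set of a monotone family.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AFHS} M. Artigiani, C. Fougeron, P. Hubert and A. Skripchenko, A note on double rotations of infinite type, arXiv:2102.11803.
\bibitem{BK} M. Boshernitzan and I. Kornfeld, Interval translation mappings, Ergodic Theory and Dynamical Systems {\bf 15} (1995) 821--832.
\bibitem{B07} H. Bruin, Renormalization in a class of interval translation maps of $d$ branches, Dynamical Systems {\bf 22} (2007) 11--24.
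\bibitem{BC} H. Bruin and G. Clack, Inducing and unique ergodicity of double rotations, Discrete and Continuous Dynamical Systems {\bf 32} (2012) 4133--4147.
\bibitem{BT} H. Bruin and S. Troubetzkoy, The Gauss map on a class of interval translation mappings, Israel Journal of Mathematics {\bf 137} (2003) 125--148.
\bibitem{CGM} E. Catsigeras, P. Guiraud and A. Meyroneinc, Complexity of injective piecewise contracting interval maps, Ergodic Theory and Dynamical Systems {\bf 40} (2020) 64--88.
\bibitem{DSS1} K. Drach, L. Staresinic and S. van Strien, Density of stable interval translation maps, arXiv:2411.14312.
\bibitem{DSS2} K. Drach, L. Staresinic and S. van Strien, Topological prevalence of finite type interval translation maps, arXiv:2605.00186.
\bibitem{FZ} S. Ferenczi and L. Q. Zamboni, Structure of $K$-interval exchange transformations: induction, trajectories, and distance theorems, Journal d'Analyse Math\'ematique {\bf 112} (2010) 289--328.
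\bibitem{KH} A. Katok and B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge University Press (1995).
\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, Annals of Mathematics {\bf 124} (1986) 293--311.
\bibitem{M82} H. Masur, Interval exchange transformations and measured foliations, Annals of Mathematics {\bf 115} (1982) 169--200.
\bibitem{MW} Y. Minsky and B. Weiss, Nondivergence of horocyclic flows on moduli space, Journal f\"ur die reine und angewandte Mathematik {\bf 552} (2002) 131--177.
\bibitem{NPR} A. Nogueira, B. Pires and R. Rosales, Topological dynamics of piecewise $\lambda$-affine maps, Ergodic Theory and Dynamical Systems {\bf 38} (2018) 1876--1893.
\bibitem{P19} B. Pires, Symbolic dynamics of piecewise contractions, arXiv:1803.01226.
\bibitem{ScT} J. Schmeling and S. Troubetzkoy, Interval translation mappings, in Dynamical Systems: From Crystal to Chaos, World Scientific (2000) 291--302.
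\bibitem{ST1} A. Skripchenko and S. Troubetzkoy, Polygonal billiards with one sided scattering, Annales de l'Institut Fourier {\bf 65} (2015) 1881--1896.
\bibitem{ST2} A. Skripchenko and S. Troubetzkoy, Entropy and complexity of polygonal billiards with spy mirrors, Nonlinearity {\bf 28} (2015) 3443--3456.
\bibitem{V82} W. Veech, Gauss measures for transformations on the space of interval exchange maps, Annals of Mathematics {\bf 115} (1982) 201--242.
\bibitem{V14} D. Volk, Almost every interval translation map of three intervals is finite type, Discrete and Continuous Dynamical Systems {\bf 34} (2014) 2307--2314.
\end{thebibliography}

\end{document}
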